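\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Gr}{Gr}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\RD}{\mathbf{R}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
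\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}
\title{\textsc{Topological Obstructions to Noncommutative Resolutions}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that a normal complex singularity carries a module-finite algebra of positive rank and finite global dimension. We prove that its local intersection cohomology vanishes in odd degrees, is of Hodge--Tate type, and has total dimension at most the number of simple modules of the algebra. The singularity need not be isolated, graded or Gorenstein. For a contraction of a smooth variety with a tilting bundle, the same method shows that the Donovan--Wemyss sheaf of contraction algebras counts the cohomology of the fibres. We then construct a flop of smooth projective Calabi--Yau $4$-folds whose base has hypersurface singularities and no noncommutative resolution, crepant or not, even complete locally. Thus Van den Bergh's existence theorem for $3$-fold flops fails in dimension four.
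\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Noncommutative algebras usually enter the study of a contraction $f\colon X\to Y$ through a tilting bundle. Van den Bergh constructed one whenever the fibres have dimension at most one \cite{VdB1}, so that every flop of smooth $3$-folds gives a noncommutative crepant resolution (NCCR) of its base. Many examples with larger fibres are now known \cite{Kal,TU,BLV,HN}. From such a bundle, Donovan and Wemyss build a sheaf of algebras $\cD$ on the non-isomorphism locus of $f$, and use it to produce derived autoequivalences when $Y$ has hypersurface singularities \cite{DW}.

For larger fibres, however, the existence of the bundle is a hypothesis. One would like to know which contractions satisfy it, and in particular whether flops do. Behind this lies a question of Dao, Iyama, Takahashi and Vial \cite[\S1]{DITV}: which singularities have a noncommutative resolution at all?

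This paper does two things.
\begin{itemize}
\item It gives a topological condition satisfied by every normal singularity with a noncommutative resolution, together with a lower bound on the size of any such resolution.
\item It shows that the condition can fail for a flop of smooth $4$-folds, which is the lowest possible dimension.
\end{itemize}

The simplest case to keep in mind is the affine cone over a plane cubic curve $C$. It has no noncommutative resolution, because its class group is not finitely generated \cite[\S2]{DITV}. The topological cause is the copy of $H^1(C)$ in the cohomology of its link. In our $4$-fold the same group appears two degrees higher, where neither the class group nor rationality of the singularities detects it.

\subsection{Intersection Cohomology}
By a \emph{weak resolution} of a local domain we mean any module-finite algebra $A$ of positive rank and finite global dimension. We write $n(A)$ for its number of simple modules. This includes NCCRs, twisted NCCRs, and the noncommutative resolutions of \cite{DITV}.

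\begin{thm}[=\ref{main}]\label{intro main}
Let $y$ be a point of a normal complex variety $Y$, and suppose that $\widehat{\cO}_{Y,y}$ has a weak resolution $A$. Then the local intersection cohomology $\IH^*_y$ satisfies the following.
\begin{enumerate}
\item $\IH^k_y=0$ for all odd $k$.
\item $\IH^{2j}_y$ is spanned by images of Chern characters of algebraic vector bundles, and is pure of Hodge type $(j,j)$.
\item $\sum_k\dim\IH^k_y\leq n(A)$.
\end{enumerate}
\end{thm}

\begin{remark}
Stafford and Van den Bergh proved that NCCRs force rational singularities \cite{SV}, and Dao found algebraic obstructions to NCCRs of hypersurfaces \cite{Dao}. The closest precursor of \ref{intro main} is \cite{DITV}. It proves finiteness results for Grothendieck groups, and combines them with the Bloch--Srinivas argument to obtain rationality for certain graded rings. For quotients of symmetric representations, P\u{a}durariu relates intersection cohomology to particular noncommutative resolutions \cite{Pad}. In \ref{intro main} the singularity and the algebra are both arbitrary.

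The proof adapts the classical method of spanning cohomology by decomposing the diagonal, which Kaledin applied to fibres of symplectic resolutions \cite{Kal}. A weak resolution need not be derived equivalent to any variety, so it does not decompose a diagonal. We show that it still gives a correspondence on a commutative resolution, which decomposes on each fibre and acts invertibly on the intersection complex.
\end{remark}

\subsection{Applications to Contractions}
When the fibres are curves, the simple modules of a contraction algebra correspond to the components of the fibre. In general they count its cohomology.

\begin{thm}[=\ref{fibres}]
Let $f\colon X\to Y$ be a contraction satisfying the tilting assumption \cite[2.3]{DW}, with $X$ smooth. Then every fibre $f^{-1}(y)$ has only even cohomology, of total dimension $1+n(\cD_y)$.
\end{thm}

Together with \ref{intro main}, this shows that tilting bundles on topologically small resolutions have the fewest possible simple modules (\ref{minimal}). This applies to the determinantal varieties treated in \cite{BLV,DW}. Our main application is the following.

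\begin{thm}[=\ref{flop}]\label{intro flop}
There is an extremal flopping contraction $f\colon X\to Y$ of a smooth projective Calabi--Yau $4$-fold, and a point $y\in Y$, with the following properties.
\begin{enumerate}
\item $Y$ has terminal hypersurface singularities, and the flop $X^+$ is smooth.
\item $\widehat{\cO}_{Y,y}$ has no weak resolution. In particular it has no NCCR.
\item Neither $X$ nor $X^+$ has a tilting complex after base change to $\widehat{\cO}_{Y,y}$.
\end{enumerate}
\end{thm}

Dao gave a $3$-fold with a crepant resolution but no NCCR; see \cite{Dao} and \cite[\S2.1]{VdB3}. That resolution contracts a divisor, namely a cone over an elliptic curve, and it suggested our choice of fibre. We know of no earlier example among $4$-fold flops.

\begin{remark}
Theorem \ref{intro main} is a necessary condition only, so it does not fully answer the question of \cite{DITV}. Nor do we settle the two main conjectures surveyed in \cite{VdB3}. Toric singularities satisfy conditions (1) and (2), so the existence of their NCCRs is not decided. The two sides of our flop are abstractly isomorphic, so they are derived equivalent.
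\end{remark}

\subsection{Conventions}
Varieties are irreducible and defined over $\bC$, points are closed, and cohomology has rational coefficients. The intersection complex $\IC_Y$ is normalised to be $\bQ$ in degree zero on the smooth locus, and $\IH^k_y:=H^k(\IC_Y)_y$. A resolution $f\colon X\to Y$ is \emph{topologically small} if, for each $k>0$, the locus in $Y$ with fibres of dimension at least $k$ has codimension greater than $2k$. In that case $\RD f_*\bQ=\IC_Y$.

\section{Weak Resolutions}

The topological arguments below need an algebra defined on a variety. This section shows how to obtain one from an algebra over a complete local ring.

\begin{defin}
Let $(R,\m)$ be a noetherian local domain with residue field $\bC$. A \emph{weak resolution} of $R$ is a module-finite $R$-algebra $A$ of finite global dimension such that $A\otimes_R\operatorname{Frac}R\neq0$.
\end{defin}

Recall that the global dimension of a module-finite $R$-algebra $A$ equals the projective dimension of $A/\rad A$. Hence a weak resolution of a normal local ring $\cO_{Y,y}$ completes to one of $\widehat{\cO}_{Y,y}$, with the same simple modules.

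\begin{example}\label{tilting gives weak}
Let $X\to Y$ be a projective resolution of a normal variety, and let $T$ be a tilting complex on $X\times_Y\Spec\widehat{\cO}_{Y,y}$. Then $\End(T)$ is a weak resolution. It is module-finite by properness, and has positive rank since a generator has full support. It has finite global dimension since the scheme is regular \cite[\S1.3]{VdB3}.
\end{example}

The following lemma is well known, and goes back to Eisenbud \cite{Eis}.

\begin{lemma}\label{perturb}
Let $L\xrightarrow{a}M\xrightarrow{b}N$ be an exact sequence of finite free modules over a noetherian local ring $(R,\m)$. For $c\gg0$, every complex $L\xrightarrow{a'}M\xrightarrow{b'}N$ congruent to it modulo $\m^c$ is exact.
\end{lemma}
\begin{proof}
Put $\m^j=R$ for $j\leq0$. By Artin--Rees there is $e\geq 0$ such that, for all $k$,
\[
\im a\cap\m^kM\subseteq a(\m^{k-e}L),\qquad
\im b\cap\m^kN\subseteq b(\m^{k-e}M).
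\]
Take $c>e$ and $x\in\ker b'\cap\m^kM$. Then $b(x)\in\m^{k+c}N$, so $b(x)=b(x_1)$ for some $x_1\in\m^{k+1}M$. Hence $x-x_1=a(w)$ with $w\in\m^{k-e}L$, and
\[
x-a'(w)=x_1+(a-a')(w)\in\ker b'\cap\m^{k+1}M.
\]
By induction $\ker b'\subseteq\im a'+\m^kM$ for every $k$. Now apply Krull's intersection theorem.
\end{proof}

\begin{prop}\label{approx}
Let $Y$ be normal, and let $A$ be a weak resolution of $\fR=\widehat{\cO}_{Y,y}$. Then there is an \'etale neighbourhood $(Y',y')$ of $(Y,y)$ and a weak resolution $A'$ of $\cO_{Y',y'}$ with $n(A')=n(A)$.
\end{prop}
\begin{proof}
Write $A$ as the cokernel of a matrix $\alpha\colon\fR^b\to\fR^a$, and choose a resolution
\[
0\to P_\ell\to\dots\to P_0\to A/\rad A\to0
\]
by finitely generated projectives, each defined by an idempotent matrix over $A$. The multiplication, the unit, the idempotents and the differentials are specified by finitely many elements of $\fR$. After adding finitely many auxiliary elements, the statement that they define an algebra and a complex of projectives is a finite system of polynomial equations.

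These data give presentations $\fR^{b_i}\xrightarrow{\beta_i}\fR^{a_i}\to P_i$ and lifts $\delta_i\colon\fR^{a_i}\to\fR^{a_{i-1}}$ of the differentials. For $1\leq i\leq\ell$, choose a matrix $K_i$ whose columns generate the kernel of
\[
(\delta_i,\beta_{i-1})\colon\fR^{a_i}\oplus\fR^{b_{i-1}}\to\fR^{a_{i-1}},
\]
and let $K_i^{+}$ denote its first $a_i$ rows. Exactness at $P_i$ means that
\begin{equation}\label{certificate}
K_i^{+}=\delta_{i+1}B_i+\beta_iC_i
\end{equation}
for some matrices $B_i$ and $C_i$, where $\delta_{\ell+1}=0$. Add the equations \eqref{certificate} and $(\delta_i,\beta_{i-1})K_i=0$ to the system. Add also equations saying that the $a\times a$ minors of $\alpha$ vanish, and that the maximal ideal $\m$ kills the cokernel of $P_1\to P_0$.

By Artin approximation \cite{Art}, for any $c\geq1$ the system has a solution in some $\cO_{Y',y'}$ congruent to the given one modulo $\m^c$. This defines an algebra $A'$ of positive rank with $A'/\m A'\cong A/\m A$, and a complex $P'_\bullet$ of projective $A'$-modules. For $c\gg0$ the new matrices $K_i$ still generate the kernels, by \ref{perturb} and faithful flatness of completion. So \eqref{certificate} shows that $P'_\bullet$ is exact in positive degrees. Its cokernel is killed by $\m$, and hence can be computed modulo $\m$, where it equals $A/\rad A=A'/\rad A'$. Thus $A'$ has finite global dimension.
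\end{proof}

\section{A Kernel $\cK$}

In this section we use an algebra of finite global dimension to construct a correspondence on a resolution, and compute its action on the cohomology of a fibre.

\begin{setup}\label{setup}
Let $Y=\Spec R$ be a normal variety, and $y\in Y$ a point with maximal ideal $\m$. Suppose given the following.
\begin{enumerate}
\item A module-finite $R$-algebra $A$ such that $A_\m$ has finite global dimension.
\item A projective birational morphism $f\colon X\to Y$ with $X$ smooth.
\item Vector bundles $\cP$ and $\cQ$ on $X$, with $R$-algebra maps $A^{\mathrm{op}}\to\End_X(\cP)$ and $A\to\End_X(\cQ)$.
\end{enumerate}
Write $F$ for the reduced fibre over $y$, and $\bar A=A/\m A$. Choose a Wedderburn decomposition $\bar A=S\oplus J$, where $J$ is the radical. Choose primitive idempotents $e_1,\dots,e_n$, one in each simple factor of $S$, so that $n=n(A_\m)$. Then
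\[
V_i:=(\cP|_F)e_i
\]
is an algebraic vector bundle on $F$. We shrink $Y$ around $y$ whenever convenient.
\end{setup}

\subsection{Construction of $\cK$}
Choose a closed embedding $\iota\colon X\to Y\times\bP$ over $Y$, where $\bP=\bP^N$. In particular $F\subseteq\bP$. Put $\cA=A\otimes_R\cO_{Y\times\bP}$, and call an $\cA$-module \emph{locally projective} if it is locally a summand of a finite free one.

\begin{lemma}
After shrinking $Y$, the left $\cA$-module $\iota_*\cQ$ has a finite locally projective resolution $\cG_\bullet$.
\end{lemma}
\begin{proof}
Resolve $\iota_*\cQ$ by finite sums of twists $\cA(-k)$. By the syzygy theorem, $A_\m[x_1,\dots,x_N]$ has finite global dimension. So a sufficiently high syzygy sheaf is locally projective along $\{y\}\times\bP$. The locus where it is not locally projective is closed, and we remove its image from $Y$.
\end{proof}

Let $q\colon X\times\bP\to X$ be the projection, and define
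\[
\cK:=q^*\cP\otimes_{(f\times1)^*\cA}(f\times1)^*\cG_\bullet,
\qquad
W:=(f\times1)^{-1}(\iota X)=X\times_YX.
\]
Each term of $\cK$ is locally a summand of a sum of copies of $q^*\cP$, and so is a vector bundle on $X\times\bP$. Away from $\iota X$ the complex $\cG_\bullet$ is bounded, exact and locally projective, so it is locally contractible. Hence $\cK$ is exact away from $W$.

\subsection{Restriction to a Fibre}
The restriction of $\cK$ to $F\times\bP$ is a tensor product over $\bar A$. The next lemma says that in topological K-theory the radical of $\bar A$ can be ignored. A \emph{bundle of projectives} will mean a topological vector bundle with a left $\bar A$-action, which is locally a summand of a trivial bundle of free modules.

\begin{lemma}\label{kunneth}
Let $(T,B)$ be a finite CW pair, and let $G_\bullet$ be a bounded complex of bundles of projectives on $T$, locally contractible over $B$. Let $V$ be a vector bundle on $F$ with a right $\bar A$-action. Then there are classes $b_i\in K^0(T,B)$ such that
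\[
[V\boxtimes_{\bar A}G_\bullet]=\sum_{i=1}^n[Ve_i]\boxtimes b_i
\quad\text{in }K^0(F\times T,F\times B).
\]
\end{lemma}
\begin{proof}
A partition of unity gives an $\bar A$-linear contracting homotopy $h$ over $B$. Replacing $h$ by $hdh$, we may assume that $h^2=0$. Then
\[
\sigma=d+h\colon G_{\mathrm{ev}}|_B\to G_{\mathrm{odd}}|_B
\]
is an isomorphism. By \cite[Part II]{ABS}, the class to be computed is the difference class of the triple $(V\boxtimes_{\bar A}G_{\mathrm{ev}},\,V\boxtimes_{\bar A}G_{\mathrm{odd}},\,1\otimes\sigma)$.

For a bundle of projectives $G$, put $\bar G=G/JG$. As $S$ is semisimple, the surjection $G\to\bar G$ has a continuous $S$-linear section. The induced map $\bar A\otimes_S\bar G\to G$ is an isomorphism, since fibrewise both sides are projective covers of $\bar G$. Make these identifications for $G_{\mathrm{ev}}$ and $G_{\mathrm{odd}}$.

Now $\sigma$ agrees modulo $J$ with $\sigma_0:=1\otimes\bar\sigma$. Since $J$ is nilpotent, $t\sigma+(1-t)\sigma_0$ is an isomorphism for all $t\in[0,1]$, so we may replace $\sigma$ by $\sigma_0$. Finally
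\[
V\boxtimes_{\bar A}(\bar A\otimes_S\bar G)=V\boxtimes_S\bar G=\bigoplus_iVe_i\boxtimes e_i\bar G,
\]
naturally in $\bar G$. So we can take $b_i$ to be the class of $(e_i\bar G_{\mathrm{ev}},e_i\bar G_{\mathrm{odd}},\bar\sigma)$.
\end{proof}

\subsection{Action on Cohomology}\label{action}
A bounded complex of vector bundles which is exact off a closed subset $W$ has a local Chern character, with components $\ch_k\in H^{2k}_W$ \cite{Ive,BFM}. We use the following standard properties.
\begin{enumerate}
\item[(a)] It is invariant under quasi-isomorphism, and is compatible with pullback and with enlarging $W$. On a finite CW pair it is the Chern character of the difference class.
\item[(b)] Suppose that the complex resolves a vector bundle of rank $r$ on a smooth subvariety $\Gamma$ of codimension $N$ in a smooth variety. Then $\ch_k=0$ for $k<N$, and $\ch_N=r[\Gamma]$.
\end{enumerate}

View $\ch_{N+k}(\cK)$ as a morphism $\bQ_W\to\bQ_{X\times\bP}[2N+2k]$. Let $p\colon W\to X$ be the second projection, so that $fp=fq$ on $W$. As usual for correspondences, we obtain morphisms
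\begin{equation}\label{phi}
\varphi_k\colon\RD f_*\bQ_X\xrightarrow{p^*}\RD(fq)_*\bQ_W
\xrightarrow{\ch_{N+k}(\cK)}\RD(fq)_*\bQ_{X\times\bP}[2N+2k]
\xrightarrow{q_*}\RD f_*\bQ_X[2k].
\end{equation}
Here $k$ may be negative. Write $\Phi$ for the sum of their stalks at $y$, which is an ungraded endomorphism of $H^*(F)$.

\begin{prop}\label{image}
In the setup \ref{setup}, the image of $\Phi$ lies in the span of $\ch(V_1),\dots,\ch(V_n)$.
\end{prop}
\begin{proof}
We have $W\cap(F\times\bP)=F\times F$. By proper base change in \eqref{phi},
\[
\Phi(\alpha)=q_*\big(p^*\alpha\cup\ch(\cK|_{F\times\bP})\big),
\]
where the Chern character lies in $H^*_{F\times F}(F\times\bP)$. Triangulate $\bP$ with $F$ as a subcomplex, and let $B$ be the complement of an open regular neighbourhood of $F$. Then $B$ is a deformation retract of $\bP\setminus F$, so that
\[
H^*_{F\times F}(F\times\bP)=H^*(F\times\bP,F\times B),
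\qquad H^*_F(\bP)=H^*(\bP,B).
\]
By construction $\cK|_{F\times\bP}=\cP|_F\boxtimes_{\bar A}\cG_\bullet|_{\{y\}\times\bP}$, and the second factor is locally contractible over $B$. So \ref{kunneth} gives
\[
\Phi(\alpha)=\sum_{i=1}^n\Big(\int_{\bP}\alpha\cup\ch(b_i)\Big)\ch(V_i).\qedhere
\]
\end{proof}

\section{Local Intersection Cohomology}

We now apply \ref{image} with bundles made from the algebra itself. We use the decomposition theorem \cite{BBD,Sai} in the following form. For a projective resolution $f\colon X\to Y$ there are morphisms
\[
\IC_Y\xrightarrow{s}\RD f_*\bQ_X\xrightarrow{\rho}\IC_Y,\qquad\rho s=\mathrm{id},
\]
whose stalks induce morphisms of mixed Hodge structures.

\begin{thm}\label{main}
Let $y$ be a point of a normal variety $Y$, and suppose that $\widehat{\cO}_{Y,y}$ has a weak resolution with $n$ simple modules. After passing to an \'etale neighbourhood, there is a projective resolution of $Y$, and algebraic vector bundles $V_1,\dots,V_n$ on its fibre over $y$, such that the $n$ classes $\rho(\ch V_i)$ span $\IH^*_y$. Consequently the following hold.
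\begin{enumerate}
\item $\IH^k_y=0$ for all odd $k$.
\item $\IH^{2j}_y$ is pure of Hodge type $(j,j)$.
\item $\sum_k\dim\IH^k_y\leq n$.
\end{enumerate}
\end{thm}
\begin{proof}
Passing to an \'etale neighbourhood does not change $\IH^*_y$. So by \ref{approx} we may assume that $Y=\Spec R$, and that we have a module-finite $R$-algebra $A$ of rank $r>0$ such that $A_\m$ is a weak resolution with $n$ simple modules.

By flattening and resolution of singularities, there is a projective resolution $f\colon X\to Y$ such that the quotient of $f^*A$ by its torsion subsheaf is locally free. The torsion subsheaf is a two-sided ideal, so $A$ acts on this quotient from both sides. Take both $\cP$ and $\cQ$ to be this quotient. We are then in the setup \ref{setup}, and we consider
\[
\psi_k:=\rho\varphi_ks\colon\IC_Y\to\IC_Y[2k].
\]
Since $\IC_Y$ is a shifted perverse sheaf, $\psi_k=0$ for $k<0$.

To compute $\psi_0$, choose a smooth dense open set $U\subseteq Y$ over which $f$ is an isomorphism and $A$ is locally free. Over $U$ we have $\cP=A$, and hence $\cK=\cG_\bullet$. This resolves a bundle of rank $r$ on $\iota(U)$, which is a section of $U\times\bP\to U$. By \S\ref{action}(b), $\varphi_0|_U$ is multiplication by $r$. An endomorphism of $\IC_Y$ is determined by its restriction to $U$, so $\psi_0=r\cdot\mathrm{id}$.

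On the stalk $\IH^*_y$, it follows that $\rho\Phi s$ is the sum of $r\cdot\mathrm{id}$ and operators which raise degree. Hence it is invertible. By \ref{image} its image lies in the span of the $\rho(\ch V_i)$, so these classes span $\IH^*_y$.

This gives (1) and (3). Since $\rho$ preserves degrees, $\IH^{2j}_y$ is spanned by the classes $\rho(\ch_jV_i)$. Each of these defines a morphism of mixed Hodge structures $\bQ(-j)\to\IH^{2j}_y$, which gives (2).
\end{proof}

For example, if the weak resolution is a local algebra then $\IH^k_y=0$ for all $k>0$. For cones over smooth hypersurfaces the obstruction is exact.

\begin{cor}
Let $H$ be a smooth projective hypersurface of positive dimension. The complete local ring at the vertex of its affine cone has a weak resolution if and only if $\deg H\leq2$ or $H$ is a cubic surface.
\end{cor}
\begin{proof}
At the vertex, $\IH^*_y$ is the primitive cohomology of $H$. By the computation of Hodge numbers of hypersurfaces \cite[Expos\'e XI]{SGA}, it satisfies \ref{main}(1) and (2) only in the cases listed. Conversely, cones of degree at most two have finite Cohen--Macaulay type, so their Auslander algebras have finite global dimension \cite{Leu}. The cone over a cubic surface has an NCCR \cite[\S7]{VdB2}.
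\end{proof}

\section{Contraction Algebras and Fibres}

Let $f\colon X\to Y$ be a contraction satisfying \cite[2.3]{DW}, with $X$ smooth. Our statements are local, so we assume that $Y$ is affine. Then $X$ has a tilting bundle $\cV$ with $\cO_X$ as a summand, and $\cV^*$ is also tilting. The algebra $\Lambda=\End_X(\cV)$ has finite global dimension. By \cite[2.15]{DW}, the sheaf $\cD$ corresponds to $\Lambda/\Lambda e\Lambda$, where $e$ is the projection onto $\cO_X$.

\begin{thm}\label{fibres}
For every $y\in Y$, the cohomology of $f^{-1}(y)$ lies in even degrees, and has total dimension $n(\Lambda_y)=1+n(\cD_y)$.
\end{thm}
\begin{proof}
Since $e\Lambda_ye=\cO_{Y,y}$ is local, exactly one simple $\Lambda_y$-module is not killed by $e$. Hence $n(\Lambda_y)=1+n(\cD_y)$.

Apply \ref{setup} with $A=\Lambda$, $\cP=\cV^*$ and $\cQ=\cV$. Evaluation gives a map $\cK\to\cO_\Gamma$, where $\Gamma\subseteq W$ is the graph of $X\to\bP$. Twisting by $\cO_\bP(k)$ and applying $\RD q_*$ gives the counit
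\[
\cV^*\otimes^{\mathbf L}_\Lambda\RD\Hom_X(\cV^*,\cO_X(k))\to\cO_X(k),
\]
which is an isomorphism since $\cV^*$ is tilting. As this holds for all $k$, the map $\cK\to\cO_\Gamma$ is a quasi-isomorphism. By \S\ref{action}(b), $\varphi_0=\mathrm{id}$ and $\varphi_k=0$ for $k<0$. So $\Phi$ is invertible, and by \ref{image} the classes $\ch(V_i)$ span $H^*(F)$.

For linear independence, let $T_j$ be the simple left $\Lambda$-module with $e_jT_j\neq0$, and put $E_j=\cV^*\otimes^{\mathbf L}_\Lambda T_j$. This complex is supported on $F$, so by d\'evissage it has a class $[E_j]\in G_0(F)$. For a coherent sheaf $E$ on $F$, the multiplicity of $T_i$ in the class of $\RD\Gamma(\cV\otimes E)$ is $\chi(V_i^*\otimes E)$. Since $\RD\Gamma(\cV\otimes E_j)=T_j$, we obtain
\[
\chi(V_i^*\otimes[E_j])=\delta_{ij}.
\]
By Riemann--Roch on $F$ \cite{BFM}, the left-hand side is a linear function of $\ch(V_i^*)$. So the $\ch(V_i^*)$ are independent, and hence so are the $\ch(V_i)$.
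\end{proof}

\begin{cor}\label{minimal}
If in addition $f$ is topologically small, then every weak resolution $A$ of $\widehat{\cO}_{Y,y}$ satisfies $n(A)\geq n(\Lambda_y)$.
\end{cor}
\begin{proof}
Here $\IH^*_y=H^*(f^{-1}(y))$, so this follows from \ref{main} and \ref{fibres}.
\end{proof}

\begin{example}
Let $Y$ be the variety of $m\times m$ matrices of rank at most $l<m$. For $k<l$, the locus of rank $k$ has codimension $(l-k)(2m-k-l)$, and the Springer resolution has fibres of dimension $(l-k)(m-l)$ over it. So this resolution is topologically small. Its central fibre is $\Gr(l,m)$, so every weak resolution at the origin has at least $\binom ml$ simple modules. The NCCR of \cite{BLV} attains this bound.
\end{example}

\section{A Four-Dimensional Flop}

In this section we construct the contraction in \ref{intro flop}. The $4$-fold will be generically a double cover of $\bP^4$, with one fibre a cone over an elliptic curve.

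\subsection{Construction}
Let $G=\Gr(2,\bC^4)$, with tautological subbundle $\mathcal U$. It is a smooth quadric in $\bP^5$, and we choose coordinates so that
\[
G=\{x_0x_1+q_1(x_2,\dots,x_5)=0\}.
\]
Choose a quadratic form $q_2(x_2,\dots,x_5)$ such that $C=\{q_1=q_2=0\}\subset\bP^3$ is a transverse intersection, and hence an elliptic curve. Then
\[
F:=G\cap\{x_1=q_2=0\}
\]
is the projective cone over $C$, with vertex $\ell_0=(1:0:\dots:0)$. The intersection defining $F$ is transverse away from $\ell_0$.

Write points of $\bP^4$ as $(v_0:v)$ with $v=(v_1,\dots,v_4)\in\bC^4$, and put
\[
T:=\{((v_0:v),\ell)\in\bP^4\times G\mid v\in\ell\}.
\]
This is the bundle of lines in $\cO\oplus\mathcal U$ over $G$, so it is a smooth $6$-fold with $\omega_T=\cO(-3,-3)$. The fibre of $T\to\bP^4$ over $o=(1:0)$ is $G$. Every other fibre is a plane in $G\subset\bP^5$. Let $X\subset T$ be the common zero locus of
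\begin{align*}
s_1&=v_0x_1+\sum_{i=1}^4v_i\lambda_i(x),\\
s_2&=v_0^2q_2(x)+v_0\sum_{i=1}^4v_i\mu_i(x)+\sum_{i,j=1}^4v_iv_j\nu_{ij}(x),
\end{align*}
where the $\lambda_i$ are general linear forms, and the $\mu_i$ and $\nu_{ij}$ are general quadratic forms. Write $g\colon X\to\bP^4$ for the projection, so that $g^{-1}(o)=F$.

\begin{lemma}\label{smooth}
$X$ is a smooth Calabi--Yau $4$-fold of Picard number two.
\end{lemma}
\begin{proof}
The linear systems containing $s_1$ and $s_2$ have no base points where $v\neq0$. By Bertini, $X$ is smooth of dimension four there. At a point of $F\setminus\{\ell_0\}$, the differentials $ds_1$ and $ds_2$ are already independent on the tangent space of $G$.

It remains to check $\ell_0$. The chart $v_0=1$ of $T$ is the total space of $\mathcal U$, whose fibre at $\ell_0$ is a plane in $\bC^4$. On this plane the two differentials are $\sum\lambda_i(\ell_0)v_i$ and $\sum\mu_i(\ell_0)v_i$. These are general linear forms, and so are independent.

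The bidegrees of $s_1$ and $s_2$ are $(1,1)$ and $(2,2)$, so $\omega_X$ is trivial by adjunction. Both bidegrees are ample, so the Lefschetz theorem gives $H^k(X)\cong H^k(T)$ for $k<4$. Hence $X$ is connected, has Picard number two, and satisfies $H^k(\cO_X)=0$ for $0<k<4$.
\end{proof}

\begin{lemma}\label{jumping}
The morphism $g$ is generically finite of degree two. Away from $o$ its fibres have dimension at most one, and those of dimension one lie over a set of dimension at most one.
\end{lemma}
\begin{proof}
Over a point other than $o$, the fibre is cut out of a plane by a linear form $\lambda$ and a quadratic form $\kappa$. Since $v\neq0$, the map from the coefficients of $s_1,s_2$ to the nine-dimensional space of pairs $(\lambda,\kappa)$ is a surjective affine-linear map.

The fibre has length two unless $\lambda=0$ or $\lambda$ divides $\kappa$, and each of these conditions has codimension three. The fibre is the whole plane only if $\lambda=\kappa=0$, which has codimension nine. The claims follow by counting dimensions in the product of $\bP^4\setminus\{o\}$ with the space of coefficients.
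\end{proof}

\subsection{Non-Existence of Resolutions}
Let $X\xrightarrow{f}Y\to\bP^4$ be the Stein factorisation of $g$. Since $F$ is connected, there is a unique point $y\in Y$ above $o$.

\begin{thm}\label{flop}
The morphism $f$ is an extremal flopping contraction, and the following hold.
\begin{enumerate}
\item $Y$ has terminal hypersurface singularities, and the flop $X^+$ is smooth.
\item $\IH^3_y\cong\bQ^2$, and $\widehat{\cO}_{Y,y}$ has no weak resolution.
\item Neither $X$ nor $X^+$ has a tilting complex after base change to $\widehat{\cO}_{Y,y}$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) By \ref{jumping}, $Y$ is a normal double cover of $\bP^4$. The anti-invariant part of its structure sheaf is reflexive of rank one, and hence invertible. So $Y$ is locally a hypersurface $w^2=\Delta$. Again by \ref{jumping}, the exceptional locus of $f$ has dimension two. It follows that $f$ is crepant and $Y$ is terminal. By \ref{smooth}, $f$ is extremal.

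For the flop we use Koll\'ar's argument \cite{Kol}. Let $\tau$ be the covering involution of $Y$, and let $D$ be the image in $Y$ of an ample divisor on $X$. Then $D+\tau^*D$ is pulled back from $\bP^4$, and so is Cartier. Hence the strict transform of $D$ under $\tau f\colon X\to Y$ is relatively anti-ample. So $\tau f$ is the flop of $f$, and its source is smooth.

(2) By \ref{jumping}, $f$ is topologically small over $Y\setminus\{y\}$. The decomposition theorem therefore gives $\RD f_*\bQ=\IC_Y\oplus\mathcal N$, with $\mathcal N$ supported at $y$. Since $\dim F=2$, the map $f$ is semismall, so $\RD f_*\bQ[4]$ is perverse. Thus $\mathcal N$ is concentrated in degree four, and $\IH^3_y=H^3(F)$.

Now $F\setminus\{\ell_0\}$ is a complex line bundle over $C$, and $F$ is its one-point compactification. By the Thom isomorphism,
\[
H^3(F)\cong H^1(C)\cong\bQ^2.
\]
So \ref{main}(1) shows that no weak resolution exists.

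(3) This follows from (2) and \ref{tilting gives weak}.
\end{proof}

\begin{remark}
Taking products with a smooth variety gives flops without weak resolutions in every dimension at least four. There are none in dimension three, by \cite{VdB1}.

The contraction in \ref{flop} is crepant, its base has hypersurface singularities, and its non-isomorphism locus has codimension at least three. These are the conditions under which \cite{DW} obtains an autoequivalence from a tilting bundle. So the tilting assumption there does not follow from the other hypotheses, even for flops of smooth varieties.
\end{remark}

\end{document}
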